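\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}

\title[Mapping tori with a fixed fiber]{Simplicial volume and group homology of mapping tori with a fixed fiber}
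\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 57R65, 20J05, 20F10}
\keywords{Simplicial volume, bounded cohomology, mapping tori, group homology, Higman embedding}

\begin{document}

\begin{abstract}
For every $n\geq 5$ we construct a closed $(n-1)$-manifold $S$ such that the simplicial volume of any closed $n$-manifold is attained by a mapping torus of $S$. More precisely, any rational homology class of degree $n$ of any finitely presented group is represented by a mapping torus of $S$, after an embedding of the group into $\pi_1(S)$ that preserves the $\ell^1$-seminorm in degree $n$. Kastenholz and Reinhold realized all simplicial volumes by mapping tori in odd dimensions $n\geq 7$, with a fiber that depends on the value. The bound $n\geq 5$ is optimal, and in even dimensions the passage to a larger group cannot be avoided.
\end{abstract}
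\maketitle

\section{Introduction}
The $\ell^1$-seminorm $\norm{\alpha}$ of a real homology class $\alpha$ is the infimum of $\sum_j|\lambda_j|$ over all singular cycles $\sum_j\lambda_j\sigma_j$ in that class. Its value on the fundamental class of a manifold $M$ is Gromov's simplicial volume $\norm{M}$ \cite{Gro82}. Throughout, manifolds are smooth, closed, connected and oriented unless we say otherwise, and diffeomorphisms preserve the orientation. The mapping torus of a diffeomorphism $\Phi$ is denoted by $T_\Phi$.

Kastenholz and Reinhold \cite[Question~1.1]{KR} asked for the possible simplicial volumes of manifolds that fiber over a sphere. We are concerned with the case of the circle.

\begin{question}\label{que:main}
Which real numbers are simplicial volumes of $n$-dimensional mapping tori?
\end{question}

The main theorem of \cite{KR} concerns odd $n\geq 7$. It states that for a finitely presented group $\Gamma$, every class in $H_n(\Gamma;\Q)$ has a non-zero multiple that is represented by a mapping torus, whose fiber has fundamental group $\Gamma$ and whose monodromy acts trivially on it. Hence in these dimensions mapping tori attain the simplicial volumes of all $n$-manifolds, which are dense in $\R_{\geq0}$ by work of Heuer and L\"oh \cite{HL21}. The case $n=5$ can be deduced from Quinn's open book theorem \cite{Qui79}.

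Even dimensions behave differently. Twisted signatures obstruct the representation of homology classes by mapping tori, and the theorem just quoted is false for every even $n$ (Proposition~\ref{prop:even}). Bucher and Neofytidis \cite{BN20} proved that all $4$-dimensional mapping tori have simplicial volume zero. In higher dimensions they obtained positive values from products, which does not determine the set of values.

In this paper we show the following.
\begin{itemize}
\item For every $n\geq5$, even or odd, mapping tori attain the simplicial volumes of all $n$-manifolds, and one fiber suffices for this. (Corollary~\ref{cor:values})
\item For $n=2,3,4$ they do not, even if the fiber may vary. (Proposition~\ref{prop:low})
\end{itemize}

As in \cite{KR}, the statement about simplicial volume comes from one about group homology. Call an injective group homomorphism \emph{$n$-isometric} if the map it induces on $H_n(-;\R)$ is injective and preserves the $\ell^1$-seminorm.

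\begin{bigthm}[A universal fiber]\label{thm:main}
For every $n\geq5$ there is an $(n-1)$-manifold $S$, with fundamental group $G$, that has the following property. For every finitely presented group $\Gamma$ and every $\alpha\in H_n(\Gamma;\Q)$ there are an $n$-isometric embedding $\iota\colon\Gamma\to G$ and a diffeomorphism $\Phi$ of $S$, fixing the base point and acting trivially on $G$, such that
\[
 f_*[T_\Phi]=\iota_*\alpha\in H_n(G;\Q),
\]
where $f\colon T_\Phi\to BG$ induces the projection $G\times\Z\to G$.
\end{bigthm}

Compared with \cite[Theorem~A]{KR}, there is no parity condition, the class itself is represented instead of a multiple, and the fiber depends on neither $\Gamma$ nor $\alpha$. The price is the embedding $\iota$, which depends on $\alpha$. It has no effect on simplicial volume, so we obtain the answer to Question~\ref{que:main} for $n\geq5$. Recall that a real number $r$ is \emph{right-computable} if $\{q\in\Q: q>r\}$ is recursively enumerable. Heuer and L\"oh \cite{HL24} showed that all simplicial volumes have this property, and asked whether it characterizes them in dimension~$4$.

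\begin{bigcor}[Simplicial volumes of mapping tori]\label{cor:values}
Let $n\geq5$ and let $S$ be as in Theorem~\ref{thm:main}. For every $n$-manifold $M$ there is a diffeomorphism $\Phi$ of $S$ with $\norm{T_\Phi}=\norm{M}$. Explicitly, the simplicial volumes of the mapping tori of $S$ are precisely the non-negative right-computable real numbers.
\end{bigcor}

\subsection*{Isometric embeddings of groups}
Our strategy is to start with a fixed supply of mapping tori and to force one of them to become homologous to $\alpha$ in a larger group. The difficulty is to do so without lowering the seminorm of $\alpha$ at all. This is achieved by the next result, which is the main step of the proof.

\begin{bigthm}[Killing homology classes isometrically]\label{thm:kill}
Let $n\geq2$, let $\Gamma$ be finitely presented, and let $R\subset H_n(\Gamma;\R)$ be spanned by finitely many rational classes. Then $\Gamma$ embeds into a finitely presented group $\Gamma'$ such that $H_n(\Gamma;\R)\to H_n(\Gamma';\R)$ has kernel $R$, and the image of any class $\xi$ has seminorm $\inf_{\eta\in R}\norm{\xi+\eta}$.
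\end{bigthm}

For a single fiber we have to impose infinitely many relations in homology. Finite presentability is then restored by a version of Higman's embedding theorem.

\begin{bigthm}[Isometric Higman embedding]\label{thm:higman}
Every countable recursively presented group has an embedding into a finitely presented group that is $n$-isometric for all $n\geq5$.
\end{bigthm}

\subsection*{Application to filling volume}
Bertolotti and Frigerio \cite{BF} defined a length function on the mapping class group of any manifold, the real filling volume. They proved that it equals the simplicial volume of the mapping torus, and that it can be non-zero in every positive dimension other than $1$ and $3$. By Corollary~\ref{cor:values}, each dimension $m\geq4$ contains one manifold on whose mapping class group this function takes all non-negative right-computable values. In particular, it has no gap at zero there.

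\subsection*{Conventions}
An $n$-cocycle on a $G$-set $X$ is a $G$-invariant function $c\colon X^{n+1}\to\R$ with vanishing homogeneous coboundary, and $\norm{c}\in[0,\infty]$ is its supremum norm. Cocycles on $G$ refer to left translation. They compute the ordinary and the bounded cohomology of $G$, and can be made alternating without changing the class or increasing the norm. The $\ell^1$-seminorm on $H_n(G;\R)=H_n(BG;\R)$ can be computed in the bar complex. See \cite{Fri17} for these facts. We also use that for $n\geq2$
\begin{equation}\label{eq:free}
 \norm{\xi_1+\xi_2}=\norm{\xi_1}+\norm{\xi_2}\quad\text{in } H_n(G_1*G_2;\R),\qquad \xi_i\in H_n(G_i;\R),
\end{equation}
see \cite{Gro82,BBFIPP}.

\section{Surgery, mapping tori, and fundamental groups}\label{sec:surgery}
In this section we show that a mapping torus over $BG$ can be replaced by one of the special form required in Theorem~\ref{thm:main}. This is close to Neumann's work on cutting and pasting groups \cite{Neu75} and to Quinn's on bordism of automorphisms \cite{Qui79}. We give a direct argument, because we need the new fiber to be independent of the monodromy.

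\begin{dfn}
Let $F$ be an $m$-manifold with a map $f\colon F\to BG$. The pair $(F,f)$ \emph{carries} a class $x\in H_{m+1}(G;\Z)$ if $x=g_*[T_\varphi]$ for some diffeomorphism $\varphi$ of $F$ and some map $g\colon T_\varphi\to BG$ whose restriction to the fiber is homotopic to $f$.
\end{dfn}

Passing to cyclic covers and reversing the circle shows that integer multiples of carried classes are carried.

\begin{prop}[Normalizing the fiber]\label{prop:surgery}
Let $G$ be finitely presented, let $F$ be a manifold of dimension $m\geq4$, and let $f\colon F\to BG$ be a map. There is an $m$-manifold $S$ with an identification $\pi_1(S)=G$ such that every class carried by $(F,f)$ is the image of $[T_\Phi]$ under the map inducing the projection $G\times\Z\to G$, for some diffeomorphism $\Phi$ of $S$ that fixes the base point and acts trivially on $G$.
\end{prop}

\begin{proof}
Any element of $\pi_1(T_\varphi)$ over the positive generator of $\pi_1(S^1)$ is represented by a section, and a section has a fiberwise tubular neighborhood $D^m\times S^1$. After an isotopy of $\varphi$ we may therefore assume that $\varphi$ fixes a disk pointwise and that the given section is the track of its center. We call this \emph{straightening} the section.

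\emph{Step 1: Surjectivity on fundamental groups.}
Let $g\colon T_\varphi\to BG$ extend $f$ and represent $x$. Straighten a section and let $h\in G$ be its image. Let $Y$ be an $m$-manifold with free fundamental group, together with a homomorphism $\pi_1(Y)\to G$ whose image commutes with $h$. The resulting map $Y\times S^1\to BG$ factors through a $2$-complex, so it represents zero. Hence the fiberwise connected sum $T_{\varphi\#\mathrm{id}_Y}$ again represents $x$.

Apply this first with $Y=S^1\times S^{m-1}$, sending the generator $z$ to $h$. The new mapping torus has a section with trivial image in $G$. Straighten it and apply the construction again, with
\[
 Y_0=\#^k(S^1\times S^{m-1})\,\#\,(S^2\mathbin{\tilde\times}S^{m-2})
\]
and a fixed epimorphism $\pi_1(Y_0)\to G$. Here the last summand is the non-trivial linear sphere bundle over $S^2$. The fiber is now $F'=F\#(S^1\times S^{m-1})\#Y_0$. Dragging one foot of the handle $z$ around a loop $w$ in $F\#Y_0$ gives a diffeomorphism of $F'$ that multiplies $z$ by $w$ and fixes $\pi_1(F\#Y_0)$. Choose $w$ with image $h^{-1}$ and reparametrize the fiber by this diffeomorphism. Then $z$ maps to $1$, so the map $F'\to BG$ no longer depends on $\varphi$ and $g$.

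We may thus assume from now on that $f$ is surjective on fundamental groups and that $F$ has a summand $S^2\mathbin{\tilde\times}S^{m-2}$.

\emph{Step 2: The manifold $S$.}
Since $G$ is finitely presented, the kernel of $f_*$ is normally generated by a finite family $a=(a_1,\dots,a_r)$ of disjoint framed circles, which we choose outside that summand. Let $K$ be the trace of surgery on $a$, a cobordism from $F$ to a manifold $F_a$. The map $f$ extends over $K$, and as $m\geq4$ the extension identifies $\pi_1(F_a)$ with $G$.

In $F_a$, any two families of $r$ disjoint nullhomotopic framed circles are ambient isotopic, framings being taken compatible with the orientation. Indeed, the underlying circles are isotopic by general position, and the two framings of a circle are interchanged by sweeping it over a $2$-sphere with non-trivial normal bundle. Let $S$ be obtained from $F_a$ by surgery on such a family. The trace of this surgery is unique up to diffeomorphism relative to $F_a$, and it identifies $\pi_1(S)$ with $G$.

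\emph{Step 3: The diffeomorphism $\Phi$.}
Let $g\colon T_\varphi\to BG$ represent $x$ and agree with $f\circ\mathrm{pr}$ on a collar $F\times[0,\varepsilon]$. Since $f\circ\varphi\simeq f$, the family $b=\varphi(a)$ also normally generates the kernel of $f_*$. After an isotopy of $\varphi$, the tubular neighborhoods of $a$ and $b$ are disjoint. Write $F_b$ and $F_{ab}$ for the results of surgery on $b$ and on $a\cup b$. Then $\varphi$ induces a diffeomorphism from $K$ to the trace $K'$ of surgery on $b$, which restricts to $\varphi_1\colon F_a\to F_b$.

Replace the collar by the double $K\cup_{F_a}(-K)$, mapped to $BG$ in the same way on both halves. The two halves cancel in homology, so the resulting manifold $M\to BG$ represents $x$. By construction, $M$ is the cobordism $(-K')\cup_F K$ from $F_b$ to $F_a$, closed up by $\varphi_1$. As $a$ and $b$ are disjoint, we may interchange the two families of handles and get
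\[
 (-K')\cup_F K\;\cong\; L'\cup_{F_{ab}}(-L)
\]
relative to the boundary. Here $L'$ is the trace of surgery on $a\subset F_b$, and $L$ is the trace of surgery on $b\subset F_a$. Both families are nullhomotopic. By Step~2 we have $F_{ab}=S$, and $\varphi_1$ extends to a diffeomorphism $L\to L'$. Let $\Phi\colon S\to S$ be its restriction to the other end. Then $M$ is the double $(-L)\cup_{F_a}L$, closed up by $\Phi$.

The fold map from this double to $L$ is an isomorphism on fundamental groups. Hence $M\to BG$ can be homotoped so that it agrees on the two halves. Replacing the double by a cylinder $S\times[0,1]$ gives a map $T_\Phi\to BG$ that represents $x$ and induces the identity $\pi_1(S)\to G$. Finally, straighten the section whose class $t$ maps to $1\in G$. The kernel of the retraction $\pi_1(T_\Phi)\to G$ is normal and meets the normal subgroup $G$ trivially, so $t$ commutes with $G$. Thus $\Phi$ acts trivially on $G$, and the retraction is the projection.
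\end{proof}

\section{Killing homology classes}\label{sec:kill}
Here we prove Theorem~\ref{thm:kill}, in a form that allows infinitely many relations. Fix $n\geq2$. The first lemma extends a cocycle over an amalgam without increasing its norm. For amenable edge groups, such extensions were constructed in \cite{BBFIPP} by evaluating at the barycenter of a tuple in the Bass--Serre tree. We adapt this idea to edge groups that are not amenable, but along which the cocycle is small. Recall that $C\leq D$ is \emph{malnormal} if $C\cap dCd^{-1}=1$ for all $d\in D\setminus C$.

\begin{lem}[Gluing along malnormal subgroups]\label{lem:glue}
There is a constant $\kappa_n\geq1$ with the following property. Let $G$ be obtained from a group $U$ by amalgamating groups $D_j$, $j\in J$, along subgroups $C_j\leq U$, where $C_j$ is malnormal in $D_j$. Let $u$ and $v_j$ be alternating $n$-cocycles on $U$ and $D_j$ that agree on $C_j$. Suppose that
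\begin{enumerate}[(i)]
\item $\norm{u}\leq1$ and $\norm{v_j}\leq1/\kappa_n$ for all $j$;
\item $|u(x_0,\dots,x_n)|\leq1/\kappa_n$ whenever two entries lie in one left coset of some $C_j$.
\end{enumerate}
Then $u$ extends to an $n$-cocycle on $G$ of norm at most $1$.
\end{lem}

\begin{proof}
The vertices of the Bass--Serre tree are the cosets $gU$ and $gD_j$, which we call $U$-vertices and $D$-vertices. Its edges are the cosets $gC_j$, labeled by $j$. Let $Z$ be the simplicial complex whose simplices are the finite subsets of vertex cosets. A simplex in two vertex cosets lies in all edge cosets between them. Hence $u$ and the $v_j$ define a $G$-invariant cocycle $\omega$ on the oriented real chain complex $C_*(Z)$. We will pull it back along an equivariant chain map $\psi_k\colon\R[G^{k+1}]\to C_k(Z)$.

\emph{Routes.}
By malnormality, $G$ acts freely on the ordered pairs $(e,e')$ of distinct edges at a common $D$-vertex. So we can choose points $b(e,e')\in e$ equivariantly. Given $x,y\in G$, let $e_1,e_1',\dots,e_l,e_l'$ be the edges of the geodesic from $xU$ to $yU$. The \emph{route} from $x$ to $y$ is the sequence
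\[
 x,\ b(e_1,e_1'),\ b(e_1',e_1),\ \dots,\ b(e_l,e_l'),\ b(e_l',e_l),\ y.
\]
Its consecutive pairs correspond to the vertices of the geodesic. We call them the entry and exit points at the respective vertex. Put $\psi_0(x)=[x]$, and let $\psi_1(x,y)$ be the sum of the oriented edges along the route, where $[p,p]=0$. The coefficients of $\psi_1(x,y)$ lie in $\{0,\pm1\}$.

\emph{Carriers.}
The \emph{hull} of $x=(x_0,\dots,x_k)$ is the subtree spanned by the vertices $x_iU$. For a vertex $v$ of the hull, let $P_v(x)\subset v$ be the set of entry and exit points at $v$ of all routes between entries of $x$, including those from $x_i$ to itself. Let $Z(x)\subset Z$ be the union of the simplices $P_v(x)$. It depends equivariantly on $x$ and contains $Z(x')$ for each face $x'$ of $x$.

The sets $P_B(x)$ of distinct $U$-vertices $B$ are disjoint. The set $P_w(x)$ of a $D$-vertex is covered by those of its neighbors in the hull and meets each of them. If we build the hull one vertex at a time, then each step glues a simplex along a non-empty face. Therefore $Z(x)$ is contractible.

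Each $P_v(x)$ has at most $2(k+1)^2$ points. It has at most two points unless $v$ is one of the $x_iU$, a branch vertex of the hull, or a neighbor of a branch vertex. The hull has at most $k+1$ leaves, so the number of simplices of dimension at least $2$ in $Z(x)$ is bounded in terms of $k$ alone.

\emph{The chain map.}
For $k\geq2$ and one tuple $x$ in each orbit, let $\psi_k(x)\in C_k(Z(x))$ be a chain of least $\ell^1$-norm with boundary $\psi_{k-1}(\partial x)$, and extend equivariantly. After deleting zero rows, the matrix of $\partial\colon C_k(Z(x))\to C_{k-1}(Z(x))$ has bounded size and entries in $\{0,\pm1\}$. So only finitely many matrices occur, and the norm of $\psi_k(x)$ is at most a constant depending on $k$ times the largest absolute value of a coefficient of $\psi_{k-1}(\partial x)$. By induction, $|\psi_k(x)|_1\leq\kappa_k$ for a constant $\kappa_k\geq1$ that depends only on $k$.

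\emph{Radial tuples.}
Call $x$ \emph{radial} if there is a $U$-vertex $B$ such that the geodesics from $B$ to the $x_iU$ pairwise meet only in $B$. In this case the route from $x_i$ to $x_{i'}$, for $i'\neq i$, enters $B$ at a point $p_i$ independent of $i'$. Moreover,
\[
 \psi_1(x_i,x_{i'})=\lambda_i+[p_i,p_{i'}]-\lambda_{i'}
\]
for chains $\lambda_i$. We have $P_B(x)=\{p_0,\dots,p_k\}$, and all other $P_v(x)$ have at most two points. For $k\geq2$ the contractible complex $Z(x)$ thus has dimension at most $k$, so a $k$-chain in it is determined by its boundary. Faces of $x$ are radial too, and induction gives
\begin{equation}\label{eq:radial}
 \psi_k(x)=[p_0,\dots,p_k]\qquad(k\geq2).
\end{equation}

\emph{The estimate.}
Put $c=\omega\circ\psi_n$. By \eqref{eq:radial}, the cocycle $c$ restricts to $u$ on $U$, and $|c(x)|\leq1$ for radial $x$.

Suppose that, for some $U$-vertex $B$, the set $P_B(x)$ contains $n+1$ points no two of which lie in one edge coset. Each point of $P_B(x)$ is an entry of $x$ or lies in an edge of the hull at $B$. So the number of these edges plus the number of indices $i$ with $x_i\in B$ is at least $n+1$. Every such edge leads to at least one entry of $x$. Hence each leads to exactly one, and $x$ is radial.

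If $x$ is not radial, it follows from (i) and (ii) that $|\omega|\leq1/\kappa_n$ on every $n$-simplex of $Z(x)$. Thus $|c(x)|\leq|\psi_n(x)|_1/\kappa_n\leq1$.
\end{proof}

The groups $D_j$ will come from two known results.
\begin{itemize}
\item \emph{Strict hyperbolization} (\cite[Theorem~7.6]{CD95}, see also \cite[Section~2]{Bel07}). For a finite simplicial complex $W$ there are a finite, piecewise hyperbolic, locally $\mathrm{CAT}(-1)$ complex $\Hyp(W)$ and a map $\Hyp(W)\to W$ that is surjective on homology. The part $\Hyp(W')$ lying over a subcomplex $W'$ is a locally convex subcomplex.
\item \emph{Extension of exact classes} (\cite[Corollary~2]{FPS15}). If $C$ is hyperbolically embedded in $D$ and $n\geq2$, then every class in the kernel of $H^n_b(C;\R)\to H^n(C;\R)$ is the restriction of a class in $H^n_b(D;\R)$. This applies to malnormal quasiconvex subgroups of hyperbolic groups \cite{Bow12,DGO17}.
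\end{itemize}

\begin{lem}[Hyperbolic nullhomologies]\label{lem:pair}
Let $\Pi$ be a group and let $V\subset H_n(\Pi;\Q)$ be a finite-dimensional subspace. There are finitely presented groups $C\leq D$ with $C$ malnormal, a homomorphism $\theta\colon C\to\Pi$ and a constant $K\geq1$ such that:
\begin{enumerate}[(i)]
\item $\theta_*$ maps both $H_n(C;\Q)$ and the kernel of $H_n(C;\Q)\to H_n(D;\Q)$ onto $V$;
\item every bounded alternating $n$-cocycle $u$ on $C$ that vanishes on $H_n(C;\Q)$ extends to an alternating cocycle on $D$ of norm at most $K\norm{u}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $V\neq0$. By Thom's theorem \cite{Tho54} there are a possibly disconnected triangulated $n$-manifold $M$ and a map $M\to B\Pi$ sending $H_n(M;\Q)$ onto $V$. Hyperbolize the suspension of $M$, which is the union of two copies of the cone $cM$. By homological surjectivity and the Mayer--Vietoris sequence, every class in $H_n(M;\Q)$ lifts to a class of $\Hyp(M)$ that vanishes in $\Hyp(cM)$.

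Join a new vertex by one edge to each component of $\Hyp(M)$. Let $X$ be the union of $\Hyp(M)$ with these edges, and let $Y$ be the component of $\Hyp(cM)\cup X$ that contains $X$. Then $Y$ is compact and locally $\mathrm{CAT}(-1)$, and $X$ is connected and locally convex in it. So both are aspherical, and $C=\pi_1(X)$ is a quasiconvex subgroup of the torsion-free hyperbolic group $D=\pi_1(Y)$. The map $\Hyp(M)\to B\Pi$ extends over $X$ and gives a homomorphism $\theta$ satisfying (i).

The components of the preimage of $X$ in $\widetilde Y$ are disjoint closed convex sets. A non-trivial element of $D$ has a unique axis, which lies in every non-empty closed convex set that the element preserves. It therefore preserves at most one of these components, and so $C$ is malnormal.

Let $u$ be as in (ii). By the extension theorem there is a bounded alternating cocycle $v$ on $D$ with $v|_C=u+\delta b$, where $b$ is bounded, alternating and $C$-invariant. Extend $b$ invariantly to $D$, by zero on tuples that do not lie in one coset of $C$. Then $v-\delta b$ extends $u$. The cocycles in (ii) form a Banach space, and so do their bounded alternating extensions to $D$. We have shown that restriction is surjective, and the open mapping theorem provides $K$.
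\end{proof}

It remains to make a given cocycle small along $C$, so as to absorb the constants $K$ and $\kappa_n$. We average it over the $N$ factors of a wreath product. The point is that a class of degree $n$ on the diagonal can be moved into only $n$ of the factors. This use of the K\"unneth decomposition of a diagonal is familiar from the construction of acyclic groups in \cite{BDH80}.

A \emph{recursive presentation} has a countable list of generators and a recursively enumerable set of relators. A homomorphism, or a countable family of homomorphisms, is \emph{computable} if words for the images of the generators can be computed.

\begin{prop}[Killing a family of classes]\label{prop:kill}
Let $\Pi$ be a finitely generated group, let $\gamma\in H_n(\Pi;\Q)$, and let $\rho_j\colon\Pi\to H$, $j\in J$, be homomorphisms. Let $R\subset H_n(H;\R)$ be the span of the classes $\rho_{j*}\gamma$. Then $H$ embeds into a group $G$ such that $H_n(H;\R)\to H_n(G;\R)$ has kernel $R$, and the image of any $\xi$ has seminorm $\inf_{\eta\in R}\norm{\xi+\eta}$.

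If $H$ is finitely presented and $J$ is finite, then $G$ is finitely presented. If $H$ is recursively presented and the family $(\rho_j)$ is computable, then $G$ is recursively presented.
\end{prop}

\begin{proof}
For $r\geq1$, push $\gamma$ forward along the diagonal $\Pi\to\Pi^r$, and let $\gamma^{(r)}$ be its K\"unneth component in $\widetilde H_*(\Pi;\Q)^{\otimes r}$. It vanishes for $r>n$. For $r\leq n$ we view $\gamma^{(r)}$ as a class of $\Pi^n$ by means of the first $r$ factors. Let $V\subset H_n(\Pi^n;\Q)$ be the span of $\gamma^{(1)},\dots,\gamma^{(n)}$. Each coordinate projection $\Pi^n\to\Pi$ maps $V$ into $\Q\gamma$.

Apply Lemma~\ref{lem:pair} to $V$ to get $C\leq D$, $\theta\colon C\to\Pi^n$ and $K$. Every finitely presented group embeds into a finitely presented acyclic group \cite{BDM83}, so let $C\leq A$ be such an embedding. Fix an integer $N\geq nK\kappa_n$ and put
\[
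 U=(H^N\rtimes\Sym_N)\times A.
\]
Regard $H$ as the diagonal subgroup of $H^N$, and $H^n$ as the product of the first $n$ factors. Let $C_j\leq H^n\times A$ be the image of the embedding
\[
 C\to H^n\times A,\qquad x\mapsto\bigl(\rho_j^{\times n}\theta(x),\,x\bigr).
\]
Define $G$ by amalgamating $U$ with a copy $D_j$ of $D$ along $C_j$, for each $j$. The claims about presentations are clear, since $C$, $D$, $\theta$, $A$ and $N$ do not depend on $j$.

\emph{The subspace $R$ vanishes in $G$.}
As $A$ is acyclic, the inclusion of $C_j$ into $U$ induces the same map on homology as $\rho_j^{\times n}\theta$. By Lemma~\ref{lem:pair}(i), the subspace $(\rho_j^{\times n})_*V$ vanishes in $G$. The diagonal image of $\gamma$ in $H_n(\Pi^N;\Q)$ is the sum, over the non-empty subsets $I\subset\{1,\dots,N\}$, of the class $\gamma^{(|I|)}$ placed in the factors indexed by $I$. Permutations of the factors are inner automorphisms of $U$. Hence
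\[
 \rho_{j*}\gamma=\sum_{r=1}^n\binom Nr(\rho_j^{\times n})_*\gamma^{(r)}\quad\text{in }H_n(U;\Q),
\]
and this class vanishes in $G$.

\emph{Cocycles vanishing on $R$ extend.}
Let $c$ be an alternating $n$-cocycle on $H$ that vanishes on $R$. For $x=((h_1,\dots,h_N)\sigma,a)\in U$ write $x(i)=h_i$, and define
\[
 u(x_0,\dots,x_n)=\frac1N\sum_{i=1}^N c\bigl(x_0(i),\dots,x_n(i)\bigr).
\]
Left multiplication permutes the coordinates $x(i)$ and multiplies them from the left. So $u$ is an alternating cocycle on $U$, and it restricts to $c$ on $H$. On $C_j$ only the first $n$ summands survive. Each of them vanishes on $H_n(C_j;\Q)$, because the coordinate projections map $V$ into $\Q\gamma$. By the Mayer--Vietoris sequence, the class of $u$ extends to $H^n(G;\R)$. As $c$ was arbitrary, the kernel of $H_n(H;\R)\to H_n(G;\R)$ is exactly $R$.

Now assume also that $\norm{c}\leq1$. Then $\norm{u}\leq1$. Right multiplication by an element of $H^n\times A$ changes at most $n$ of the coordinates $x(i)$. Since $c$ is alternating,
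\[
 |u(x_0,\dots,x_n)|\leq\frac nN\leq\frac1{K\kappa_n}
\]
whenever two entries lie in one left coset of $C_j$. In particular this bounds $u|_{C_j}$, which therefore extends to an alternating cocycle $v_j$ on $D_j$ with $\norm{v_j}\leq1/\kappa_n$. By Lemma~\ref{lem:glue}, $c$ extends to a cocycle on $G$ of norm at most $1$.

\emph{The seminorm.}
Let $\xi\in H_n(H;\R)$ and $s=\inf_{\eta\in R}\norm{\xi+\eta}$. The image of $\xi$ has seminorm at most $s$. In the bar complex of $H$, the number $s$ is the distance from a cycle representing $\xi$ to the space of cycles with class in $R$. The Hahn--Banach theorem and alternation give a cocycle $c$ as above with $\norm{c}\leq1$ and $\langle c,\xi\rangle=s$. Its extension to $G$ shows that the image of $\xi$ has seminorm at least $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kill}]
Kill the given rational classes one after the other by Proposition~\ref{prop:kill}, each time with $\Pi=H$ and the identity as the only homomorphism.
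\end{proof}

\section{Finite presentability}\label{sec:higman}
We now prove Theorem~\ref{thm:higman}. Higman's theorem \cite{Hig61}, combined with the standard embedding of a countable group into a $2$-generator group, says that every recursively presented group has a computable embedding into a finitely presented group. It gives no control on cocycles. We will therefore apply it only to subgroups that fix a point of a set on which the cocycles are defined. Note that a subgroup of a recursively presented group generated by a computable list of words is recursively presented on this list.

Let a group $U$ act on a set $X$. We use two ways of enlarging the pair $(U,X)$, in which $s$ runs through an arbitrary index set.
\begin{enumerate}[(E1)]
\item Let $A_s$ and $A_s'$ be ordered triples of distinct points of $X$. Let $U'$ be the free product of $U$ with a free group on letters $t_s$. Let $X'$ be the quotient of the $U'$-set $U'\times_UX$ by the relations $t_sA_s=A_s'$.
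\item Let $C_s\leq U$ fix pointwise a set $A_s\subset X$ with one or two elements, and let $C_s\leq J_s$. Let $U'$ be obtained from $U$ by amalgamating the $J_s$ along the $C_s$. Let $X'$ be the quotient of the $U'$-set $U'\times_UX$ by the relations saying that $J_s$ fixes $A_s$ pointwise.
\end{enumerate}
The next lemma is another variant of the barycenter argument of \cite{BBFIPP}.

\begin{lem}[Gluing along at most three points]\label{lem:small}
In both cases $X$ embeds into $X'$. For $n\geq5$, every alternating $n$-cocycle $c$ on the $U$-set $X$, bounded or not, extends to an alternating cocycle on the $U'$-set $X'$ with the same norm.
\end{lem}

\begin{proof}
Consider the Bass--Serre tree of $U'$. Assign a copy $X_v=gX$ of $X$ to the vertex $v=gU$, and a copy $gA_s$ of $A_s$ to the vertex $gJ_s$. Assign to an edge $e$ of type $s$ a copy $X_e$ of $A_s$, with its two injections into the adjacent vertex sets. Then $X'$ is obtained by gluing the $X_v$ along the $X_e$. Since we glue along injections over a tree, each $X_v$ embeds into $X'$. Moreover, the vertices and edges whose sets contain a given point $x$ form a subtree $\mathcal T_x$.

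Edge stabilizers fix their edge sets pointwise, so we can choose points $a_e\in X_e$ equivariantly. Define $p_v\colon X'\to X_v$ to be the identity on $X_v$, and otherwise by $p_v(x)=a_e$, where $e$ is the first edge from $v$ towards $\mathcal T_x$. Let $c_v$ be the translate of $c$ if $v=gU$, and zero otherwise. Put
\[
 c'(x_0,\dots,x_n)=\sum_v c_v(p_vx_0,\dots,p_vx_n).
\]

We claim that at most one summand is non-zero. Suppose that those of $v\neq w$ are both non-zero, and let $e$ be an edge between $v$ and $w$. The $x_i$ are distinct, so at most three of them lie in $X_e$. For each of the others, $\mathcal T_{x_i}$ lies on one side of $e$. All those on the side of $w$ have the same image under $p_v$, so there is at most one of them. The same holds on the side of $v$. Thus $n+1\leq5$, a contradiction.

Each summand satisfies the cocycle identity, so $c'$ is an invariant alternating cocycle with $\norm{c'}\leq\norm{c}$. If all $x_i$ lie in $X_v$ and $w\neq v$, then all $p_wx_i$ lie in a single edge set, and the summand of $w$ vanishes. Hence $c'$ extends $c$.
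\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higman}]
Let $H$ be recursively presented. It acts on $X=H\times\{0,1,2\}$, and we put $o_i=(1,i)$. We enlarge $(H,X)$ three times and arrive at a finitely presented group $G$. This suffices. Indeed, an alternating $n$-cocycle on $H$ pulls back to $X$, extends by Lemma~\ref{lem:small}, and pulls back to $G$ along the orbit map of $o_0$. So every such cocycle extends to $G$ with the same norm, and $H\to G$ is $n$-isometric by duality.

\emph{First enlargement.}
Write $\one=(1,1,1)\in H^3$, and let $H$ act diagonally on $H^3$. Let $U$ be generated by $H$ and symbols $t(\sigma)$, for $\sigma=(\sigma_0,\sigma_1,\sigma_2)\in H^3$, subject to
\[
 t(h\sigma)=h\,t(\sigma),\qquad t(\one)=1.
\]
This is the free product of $H$ with a free group having one generator for each orbit other than that of $\one$. By (E1) we can arrange that $t(\sigma)o_i=(\sigma_i,i)$ for all $\sigma$ and $i$. The group $U$ is recursively presented: index the symbols by triples of words, and identify two symbols whenever the triples are found to be equal in $H^3$.

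Put $e(\sigma,\tau)=t(\sigma)^{-1}t(\tau)$. For $i\neq j$, let $U_{ij}=U_{ji}$ be generated by the $e(\sigma,\tau)$ with $\sigma_i=\tau_i$ and $\sigma_j=\tau_j$. This subgroup fixes $o_i$ and $o_j$. Let $\widehat U$ be the quotient of $U_{01}*U_{02}*U_{12}$ by all words that involve at most two of the factors and are trivial in $U$. We claim that $\widehat U\to U$ is an isomorphism. The argument is the usual one for presenting a group by means of a simply connected complex (compare \cite{Bro84}), here the join of three copies of $H$.

A \emph{gallery} is a sequence in $H^3$ in which each step changes at most one coordinate. Multiplying the elements $e(\cdot,\cdot)$ of its steps gives its value in $\widehat U$. A closed gallery with one constant coordinate has value $1$, because the product involves only two factors and telescopes in $U$. So the value is unchanged if we swap consecutive steps in different coordinates, or merge consecutive steps in the same coordinate. Every gallery can be sorted in this way, and hence its value $\hat e(\sigma,\tau)$ depends only on its endpoints. We have
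\[
 \hat e(h\sigma,h\tau)=\hat e(\sigma,\tau),\qquad \hat e(\sigma,\tau)\,\hat e(\tau,\upsilon)=\hat e(\sigma,\upsilon).
\]
Therefore $h\mapsto\hat e(\one,h\one)$ and $t(\sigma)\mapsto\hat e(\one,\sigma)$ define a homomorphism $U\to\widehat U$. It is inverse to the natural map on generators, which proves the claim.

\emph{Second enlargement.}
Embed each $U_{ij}$ computably into a finitely presented group $J_{ij}$, and apply (E2) with the sets $\{o_i,o_j\}$. The resulting group $U'$ is recursively presented. By the claim, it is a quotient of $J_{01}*J_{02}*J_{12}$ by relators that each involve at most two factors. For $\{i,j,k\}=\{0,1,2\}$, the subgroup $U_i'=\langle J_{ij},J_{ik}\rangle$ is finitely generated and recursively presented, and it fixes $o_i$.

\emph{Third enlargement.}
Embed each $U_i'$ into a finitely presented group $W_i$, and let $G$ be the result of (E2) with the sets $\{o_i\}$. Every defining relation of $U'$ is a relation in some $U_i'$, and so follows from the relations of $W_i$. Hence $G$ is the quotient of $W_0*W_1*W_2$ that identifies the two copies of each $J_{ij}$. As the $J_{ij}$ are finitely generated, $G$ is finitely presented.
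\end{proof}

\section{The universal fiber}\label{sec:universal}
In this section we prove Theorem~\ref{thm:main} and deduce Corollary~\ref{cor:values}. Fix $n\geq5$. We first need one fiber that carries infinitely many classes which are independent in a uniform way. For this we use two theorems.
\begin{itemize}
\item (Mosher \cite{Mos97}) There is an oriented bundle $Y\to S^1\vee S^1$, with fiber a closed hyperbolic surface $\Sigma$, such that $\pi_1(Y)$ is a hyperbolic group.
\item (Mineyev \cite{Min01}) If a hyperbolic group $\pi$ acts by linear isometries on a Banach space $W$, then $H^k_b(\pi;W)\to H^k(\pi;W)$ is surjective for $k\geq2$.
\end{itemize}

\begin{lem}[Independent mapping tori]\label{lem:family}
There are a recursively presented group $\Lambda$, an $(n-1)$-manifold $F$ with a map $f\colon F\to B\Lambda$, an aspherical $n$-manifold $E$, a computable family $q_j\colon\pi_1(E)\to\Lambda$, $j\in\Z$, and $\varepsilon>0$ with the following properties. The classes $\beta_j=q_{j*}[E]$ are carried by $(F,f)$, and
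\[
 \Bigl\lVert\sum_j t_j\beta_j\Bigr\rVert\geq\varepsilon\sum_j|t_j|
\]
for all finitely supported real sequences $(t_j)$.
\end{lem}

\begin{proof}
Mosher's space $Y$ is a finite aspherical $3$-complex. Let $T\subset Y$ be the mapping torus over the first circle, and let $\widehat Y\to Y$ be the infinite cyclic cover that unwinds the second circle. Then $\widehat Y$ is the union of $\Sigma\times\R$ with copies $T_j$ of $T$, where $T_j$ is attached along its fiber $\Sigma\times\{j\}$. Let $P$ be a hyperbolic manifold of dimension $n-3\geq2$, and put
\[
 B\Lambda=\widehat Y\times P,\qquad F=\Sigma\times\{0\}\times P,\qquad E=T\times P.
\]
Let $f$ be the inclusion, and let $q_j$ be induced by $E\cong T_j\times P$. The $q_j$ are the conjugates of $q_0$ by the powers of one element of $\pi_1(Y\times P)$, and their images generate $\Lambda$. This gives the statements about computability. Sliding the fiber along $\Sigma\times\R$ shows that $(F,f)$ carries each $\beta_j$.

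Fix a positively oriented $3$-cell of $T$. Send its lift in $T_j$ to the basis vector $\delta_j\in\ell^1(\Z)$, and all other $3$-cells of $\widehat Y$ to zero. This cellular cochain is equivariant, and it is a cocycle for dimension reasons. It defines a class in $H^3(\pi_1(Y);\ell^1(\Z))$, which is bounded by Mineyev's theorem. The subgroup $\pi_1(\widehat Y)$ acts trivially on $\ell^1(\Z)$, and the restriction of the class to it takes the value $\delta_j$ on $[T_j]$. The cross product with a bounded class of top degree on $P$ gives a bounded $\ell^1(\Z)$-valued cocycle $c$ on $\Lambda$ with $\langle c,\beta_j\rangle=\delta_j$. Therefore $\sum_j|t_j|\leq\norm{c}\cdot\norm{\sum_jt_j\beta_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the data of Lemma~\ref{lem:family}. Note that $\norm{E}\geq\norm{\beta_0}\geq\varepsilon$. Fix an integer $k$ with $k\varepsilon\geq\norm{E}$.

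\emph{Construction of $G$ and $S$.}
Consider the pairs consisting of a finite presentation and a tuple of words that defines a homomorphism from $\pi_1(E)$ to the presented group. They form a recursively enumerable set. List them computably as $\rho_j\colon\pi_1(E)\to\Gamma_j$, $j\in\Z$, and let $\Gamma_\infty$ be the free product of the $\Gamma_j$. Apply Proposition~\ref{prop:kill} with
\[
 H=\Gamma_\infty*\Lambda,\qquad \Pi=\pi_1(E)*\pi_1(E),\qquad \gamma=[E]_1-k[E]_2
\]
and the homomorphisms $\rho_j*q_j$, where $[E]_i$ is the class of the $i$-th free factor. The resulting group is recursively presented. By Theorem~\ref{thm:higman} it embeds $n$-isometrically into a finitely presented group $G$. We have
\begin{equation}\label{eq:relation}
 \rho_{j*}[E]=k\beta_j\quad\text{in }H_n(G;\Q)\text{ for all }j.
\end{equation}
Let $S$ be the manifold that Proposition~\ref{prop:surgery} assigns to $F\to B\Lambda\to BG$.

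\emph{Each $\Gamma_i\to G$ is $n$-isometric.}
As $\Gamma_i$ is a retract of $\Gamma_\infty$, it suffices to treat $\Gamma_\infty$. For $\xi\in H_n(\Gamma_\infty;\R)$, equation \eqref{eq:free} and Lemma~\ref{lem:family} give the following estimate in $H_n(H;\R)$:
\begin{align*}
 \Bigl\lVert\xi-\sum_jt_j\bigl(\rho_{j*}[E]-k\beta_j\bigr)\Bigr\rVert
 &=\Bigl\lVert\xi-\sum_jt_j\,\rho_{j*}[E]\Bigr\rVert+k\Bigl\lVert\sum_jt_j\beta_j\Bigr\rVert\\
 &\geq\norm{\xi}+\bigl(k\varepsilon-\norm{E}\bigr)\sum_j|t_j|\;\geq\;\norm{\xi}.
\end{align*}
So the seminorm of $\xi$ is preserved. The $\beta_j$ are linearly independent, so no non-zero $\xi$ lies in the span of the classes that were killed.

\emph{Representing a given class.}
Let $\Gamma$ and $\alpha$ be given, and choose an integer $l\geq1$ with $l\norm{E}\geq\norm{\alpha}$. By Theorem~\ref{thm:kill}, the group $\Gamma*\pi_1(E)$ embeds into a finitely presented group $\Gamma'$ in which exactly the line spanned by $\alpha-l[E]$ is killed. This line meets $H_n(\Gamma;\R)$ trivially, and for $\xi\in H_n(\Gamma;\R)$ we have
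\[
 \norm{\xi-t(\alpha-l[E])}=\norm{\xi-t\alpha}+|t|\,l\norm{E}\geq\norm{\xi}.
\]
Hence $\Gamma\to\Gamma'$ is $n$-isometric. The homomorphism $\pi_1(E)\to\Gamma'$ occurs in our list as some $\rho_j$. Let $\iota$ be the composite $\Gamma\to\Gamma'=\Gamma_j\to G$. It is $n$-isometric, and $\iota_*\alpha=lk\beta_j$ by \eqref{eq:relation}. The class $lk\beta_j$ is carried by $F\to BG$, so Proposition~\ref{prop:surgery} provides $\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
By Gromov's mapping theorem \cite{Gro82}, a map that is surjective on fundamental groups with amenable kernel preserves the $\ell^1$-seminorm. In Theorem~\ref{thm:main} we therefore have $\norm{T_\Phi}=\norm{\iota_*\alpha}=\norm{\alpha}$. Taking for $\alpha$ the image of $[M]$ in $H_n(\pi_1(M);\Q)$ proves the first assertion.

Simplicial volumes are right-computable \cite{HL24}, and $\norm{S\times S^1}=0$. By Theorems~\ref{thm:main} and~\ref{thm:higman}, it remains to realize each right-computable $r>0$ as the seminorm of a rational class of degree $n$ of a recursively presented group. The analogous statement for stable commutator length is due to Heuer \cite{Heu19}.

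Let $M$ be a hyperbolic $n$-manifold whose holonomy has algebraic entries, for instance an arithmetic one. The number $\nu=\norm{M}$ is the volume of $M$ divided by that of the regular ideal simplex \cite{Gro82,HM81}. In the Klein model, both volumes are integrals of $(1-|x|^2)^{-(n+1)/2}$ over polytopes with algebraic vertices. They are thus periods, and periods are computable \cite{TZ10}. So $\nu$ is computable, and the set
\[
 I=\{q\in\Q: |q|\,r<\nu\}
\]
is recursively enumerable.

Let $H$ be the free product of copies of $\pi_1(M)$ indexed by $I$, with fundamental classes $\mu_q$. Apply Proposition~\ref{prop:kill}, with $\Pi$ the free product of three copies of $\pi_1(M)$, to kill the span $R$ of the classes $\mu_p+\mu_q-\mu_{p+q}$ with $p,q,p+q\in I$. Modulo $R$ we have $\mu_{aq}=a\mu_q$ whenever $a\in\Z$ and $q,aq\in I$. Finitely many elements of $I$ are always integer multiples of a single one. Hence $\sum_qt_q\mu_q$ lies in $R$ if and only if $\sum_qt_q\,q=0$. By \eqref{eq:free}, for any non-zero $p\in I$ the image of $\mu_p/p$ has seminorm
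\[
 \inf\Bigl\{\nu\sum_q|t_q|\ :\ \sum_qt_q\,q=1\Bigr\}=\frac{\nu}{\sup I}=r.\qedhere
\]
\end{proof}

\section{Sharpness}\label{sec:sharp}
We finish by deriving from known results that both restrictions in Theorem~\ref{thm:main} are necessary. The first statement shows that the embedding $\iota$ is needed in each even dimension, even if one allows multiples of $\alpha$ and arbitrary fibers. The obstruction is classical, see \cite{Neu75} and \cite[\S8]{Gro96}.

\begin{prop}[The group has to be enlarged]\label{prop:even}
Let $\Sigma$ be a surface of genus $g\geq2$ and let $k\geq1$. Every map $f$ from a $2k$-dimensional mapping torus $T$ to $\Sigma^k$ has degree zero.
\end{prop}

\begin{proof}
A lift of a Fuchsian representation to $SU(1,1)$ defines a flat hermitian bundle on $\Sigma$, whose positive and negative parts are line bundles of degrees $\pm(g-1)$. Let $W$ be its $k$-fold external tensor power. Then $\operatorname{ch}(W^+-W^-)$ is a non-zero class of top degree on $\Sigma^k$. By the twisted signature theorem \cite{Lus72}, the signature of the intersection form on $H^k(T;f^*W)$ is a non-zero constant times $\deg f$.

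Let $F$ be the fiber of $T$. The two maps in the exact sequence
\[
 H^{k-1}(F;f^*W)\to H^k(T;f^*W)\to H^k(F;f^*W)
\]
are adjoint under Poincar\'e duality. So the image of the first is its own orthogonal complement, and the signature vanishes.
\end{proof}

\begin{prop}[Low dimensions]\label{prop:low}
For $n=2,3,4$ there is an $n$-manifold whose simplicial volume is not that of any $n$-dimensional mapping torus.
\end{prop}

\begin{proof}
Mapping tori have simplicial volume zero for $n=2$, where they are tori, and for $n=4$ by \cite{BN20}. In these cases any hyperbolic manifold will do.

For $n=3$ take the Weeks manifold $M$, the unique orientable hyperbolic $3$-manifold of least volume \cite{GMM09,Mil09}. A $3$-dimensional mapping torus $T$ with $\norm{T}>0$ is irreducible. Its simplicial volume is the total volume of its hyperbolic pieces divided by the volume of the regular ideal tetrahedron \cite{Gro82,Som81}. So $\norm{T}=\norm{M}$ would force $T$ to be diffeomorphic to $M$. This is impossible, as $M$ is a rational homology sphere.
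\end{proof}

\end{document}
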